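\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\Ti}{Ti}

\title{The Smallest Limit Point of Nonreciprocal Mahler Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Smyth proved that an irreducible nonreciprocal integer polynomial has Mahler measure at least $1.3247\ldots$, and Boyd found that these measures accumulate at $\beta=M(1+x+y)=1.3813\ldots$ We prove that $\beta$ is their smallest limit point. More precisely, for some $\delta>0$, all but finitely many of the measures below $\beta+\delta$ are measures of trinomials. We also prove that $\beta$ is the least measure of an irreducible nonreciprocal polynomial depending essentially on several variables.
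\end{abstract}

{\footnotesize\tableofcontents}

\section{Introduction}

\textit{A polynomial $F\in\Z[z]$ will be called nonreciprocal if it is irreducible, $F(0)\ne0$, and $z^{\deg F}F(1/z)\ne\pm F(z)$.}

\bigskip

The Mahler measure $M(F)$ of a non-zero polynomial in one or several variables is the geometric mean of $|F|$ on the unit torus. Lehmer asked whether the measures of integer polynomials can approach~$1$ from above. For nonreciprocal polynomials this was answered by Smyth~\cite{Sm71}.

\begin{theorem}[Smyth]
\label{tsmyth}
A nonreciprocal polynomial $F$ satisfies
$$
M(F)\ge\theta_0=M(z^3-z-1)=1.32471\ldots
$$
\end{theorem}

This theorem does not tell us how the set $\mathcal L$ of measures of nonreciprocal polynomials continues beyond its least element. Smyth showed that $\theta_0$ is isolated in~$\mathcal L$, and Dixon and Dubickas~\cite{DD04} that $\mathcal L$ has no further element below $1.32497$. In the other direction, Boyd~\cite{Bo81} found that $\mathcal L$ accumulates at
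$$
\beta=\lim_{n\to\infty}M(z^n+z+1)=M(1+x+y)=1.38135\ldots,
$$
a number evaluated by Smyth~\cite{Sm81}. It has remained the smallest known limit point of~$\mathcal L$; see the survey~\cite{Sm08}. Is there a smaller one? The results known to us in this direction restrict the shape of the polynomial. For instance, Borwein, Hare and Mossinghoff~\cite{BHM04} treat polynomials with odd coefficients, while Dobrowolski and Smyth~\cite{DS17} and Smyth~\cite{Sm18} study limits of measures of polynomials with a bounded number of terms.

In this article we answer the question without any restriction.

\begin{theorem}
\label{tmain}
There exist $\delta>0$ and a finite set $\mathcal E\subset\Z[z]$ with the following property. If $F$ is nonreciprocal and $M(F)<\beta+\delta$, then
\begin{itemize}
\item either $F=\pm E(z^d)$ with $E\in\mathcal E$ and $d\ge1$,
\item or $\pm F$ is a trinomial $z^n\pm z^k\pm1$ divided by a (possibly empty) product of cyclotomic polynomials.
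\end{itemize}
\end{theorem}

\begin{corollary}
\label{cmain}
The number $\beta$ is the smallest limit point of~$\mathcal L$, and the only one below $\beta+\delta$. The elements of $\mathcal L$ smaller than $\beta$ form an increasing sequence converging to~$\beta$.
\end{corollary}

The last step of the proof is a compactness argument, and we do not obtain a value of~$\delta$ or a list of the elements of~$\mathcal E$.

The principal ingredient is a sharp analogue of Theorem~\ref{tsmyth} in several variables. By a \textsl{signed monomial} we mean $\pm x_1^{e_1}\cdots x_r^{e_r}$ with $e_i\in\Z$. Two of them are \textsl{independent} if their exponent vectors are linearly independent.

\begin{theorem}
\label{tseveral}
Let $F\in\Z[x_1^{\pm1},\ldots,x_r^{\pm1}]$ be coprime with $F(x_1^{-1},\ldots,x_r^{-1})$, and let its Newton polytope have dimension at least~$2$. Then $M(F)\ge\beta$. Equality holds if and only if $F$ is a sum of three signed monomials.
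\end{theorem}

Like Salem~\cite{Sa44} and Smyth~\cite{Sm71}, we work with the quotient of $F$ by its reciprocal polynomial, written as a ratio of two bounded analytic functions. Sections~\ref{sprel}--\ref{sbinom} contain the analytic lemmas. Theorem~\ref{tseveral} is proved in Section~\ref{sseveral}. In Section~\ref{sshort} we show that a nonreciprocal polynomial of bounded measure has a multiple of bounded length. This allows us, in Section~\ref{slimit}, to deduce Theorem~\ref{tmain} and Corollary~\ref{cmain}.

\section{Preliminaries}
\label{sprel}

\subsection{Measures and Heights}

Integrals without limits are taken over unit tori, with respect to the Haar probability measure. We write $m(F)=\int\log|F|=\log M(F)$. This is additive in $F$, and non-negative on non-zero integer Laurent polynomials. We set
$$
\mu=\log\beta=0.32306\ldots,\qquad\text{so that}\qquad \mu<0.3231,\quad e^{-\mu}>0.7239.
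$$

For non-zero integer Laurent polynomials $P,Q$ in $r$ variables put
$$
m(P,Q)=\int\log\max\{|P|,|Q|\}.
$$
The \textsl{height} of a non-zero $R\in\Q(x_1,\ldots,x_r)$ is $\hgt(R)=m(P,Q)$, where $R=P/Q$ with $P,Q$ coprime over~$\Z$. (It is one of the heights of Moriwaki~\cite{Mo00}.) Without coprimality we have $\hgt(P/Q)\le m(P,Q)$. The height is unchanged if we invert~$R$, multiply it by a signed monomial, or replace the variables by signed monomials with linearly independent exponent vectors.

We call $R$ \textsl{unimodular} if $|R|=1$ almost everywhere on the torus. We call it \textsl{degenerate} if it is a monomial times a rational function of a single monomial. For independent signed monomials $u,v$ the function
$$
T(u,v)=\frac{1+u+uv}{1+v+uv}
$$
is unimodular. Its numerator and denominator are coprime, since their common zeros satisfy $u=v$ and $1+u+u^2=0$. Hence it is non-degenerate, of height~$\mu$. Note that $1/T(u,v)=T(v,u)$.

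For $\omega\in\R^r$, the \textsl{initial form} $\ini_\omega P$ is the sum of the terms $ax^e$ of~$P$ with minimal $\omega\cdot e$. We set $\ini_\omega(P/Q)=\ini_\omega P/\ini_\omega Q$. For $\omega'$ close to $\omega$ we have $\ini_{\omega'}R=\ini_{\omega'}\ini_\omega R$.

\subsection{Some Integrals}

For $\eta$ on the unit circle put
\begin{equation}
\label{enota}
s=|1-\eta|,\quad t=|1+\eta|,\quad h_1=\arsinh\frac s4,\quad \kappa=\cosh h_1,\quad W=\frac{st^2}{128\kappa^3}.
\end{equation}
Thus $s=2\sin\phi$ and $t=2\cos\phi$, with $\phi$ uniformly distributed in $[0,\pi/2]$, and $\int\log s=\int\log t=0$. Let
$$
\Ti(a)=\int_0^a\frac{\arctan z}z\,dz=a-\frac{a^3}{3^2}+\frac{a^5}{5^2}-\cdots.
$$
We will use the values
\begin{align}
\label{eint1}
\int h_1&=\frac2\pi\Ti\Bigl(\frac12\Bigr)=0.31017\ldots,\\
\label{eint2}
\int\log\kappa&=\log\frac{2+\sqrt5}4=0.05734\ldots,\\
\label{eint3}
\int W&=\frac1\pi\int_0^1\frac{z^2\,dz}{(5-z^2)^{3/2}}=\frac1\pi\Bigl(\frac12-\arctan\frac12\Bigr)=0.01157\ldots
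\end{align}
For~\eqref{eint1}, differentiate $\int_0^{\pi/2}\arsinh(a\sin\phi)\,d\phi$ with respect to~$a$. Since $\kappa^2=1+s^2/16$, equality~\eqref{eint2} is Jensen's formula. In~\eqref{eint3} we substituted $z=\cos\phi$.

\section{Lemmas on Bounded Functions}

\subsection{Quotients of Schur Functions}

A \textsl{Schur function} is a holomorphic function $f(y)=\sum f_ny^n$ on the open unit disc with $|f|\le1$. Fix $j\ge1$ and assume that $\sigma=1-|f_0|^2>0$. The function $\sum f_{nj}y^{nj}$ is an average of rotations of~$f$, so it is a Schur function of~$y^j$. The classical inequalities of Schur, applied to it, give
\begin{equation}
\label{eschur}
|f_j|\le\sigma,\qquad \Bigl|f_{2j}+\frac{\bar f_0f_j^2}\sigma\Bigr|\le\sigma-\frac{|f_j|^2}\sigma.
\end{equation}
If $|f_j|=\sigma$, then the average is a M\"obius function of $y^j$ having modulus~$1$ on the circle, and so all the rotations coincide with it. Thus,
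\begin{equation}
\label{emob}
|f_j|=\sigma\quad\Longrightarrow\quad f=\frac{f_0+\gamma y^j}{1+\bar f_0\gamma y^j},\qquad\gamma=\frac{f_j}\sigma.
\end{equation}

The following lemma refines, for complex coefficients, the two cases in Smyth's proof of Theorem~\ref{tsmyth}.

\begin{lemma}
\label{lschur}
Let $f,g$ be Schur functions with $f(0)=g(0)=e^{-h}$ and ${f/g=1+by^j+O(y^{j+1})}$, where $b\ne0$. Put
$$
s=|b|,\qquad h_1=\arsinh(s/4),\qquad\kappa=\cosh h_1,\qquad X=4\sinh h.
$$
\begin{enumerate}
\item
\label{ifirst}
We have $h\ge h_1$.
\item
\label{iinter}
If $f/g=1+by^j+ay^i+O(y^{i+1})$ with $j<i<2j$, then
$$
e^{2(h-h_1)}\ge1+\Bigl(\frac{|a|}{4e^{h_1}\kappa}\Bigr)^2.
$$
\item
\label{isecond}
If $f/g=1+by^j+(b'+b^2/2)y^{2j}+O(y^{2j+1})$, then $|b'|\le X\kappa^2$. If, in addition, $X^2\le2s^2$, then
\begin{equation}
\label{esecond}
X^2-s^2\ge(2|b'|/s)^2\tanh^2h,
\end{equation}
and in the case of equality $f/g$ is determined by $j,h,b,b'$.
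\end{enumerate}
\end{lemma}

\begin{proof}
Put $c=e^{-h}$ and $\sigma=1-c^2$, so that $X=2\sigma/c$. Note that $c<1$ because $b\ne0$. We have $f_j-g_j=cb$. Hence $cs\le2\sigma$, which is item~\ref{ifirst}.

For item~\ref{iinter} put $d=i-j$, so that $0<d<j$ and
$$
f_d=g_d,\qquad f_i-g_i=bg_d+ca.
$$
Set $\lambda=e^{h_1}$ and $\alpha=\lambda^{-1}b/s$; then $|b/2+\alpha|=\lambda$. The functions $(1+\alpha y^j)f$ and $(1-\alpha y^j)g$ have squared $L^2$-norm at most $1+\lambda^{-2}$. So the squared norms of their half-sum and half-difference add up to at most $1+\lambda^{-2}$. Keeping the coefficients of index $0,d$ in the half-sum and of index $j,i$ in the half-difference, we get
$$
c^2+|g_d|^2+c^2\lambda^2+\bigl|(b/2+\alpha)g_d+ca/2\bigr|^2\le1+\lambda^{-2}.
$$
The two terms involving $g_d$ add up to at least $c^2|a|^2/(4+4\lambda^2)$. Dividing by $c^2(1+\lambda^2)$ and using $1+\lambda^2=2\lambda\kappa$, we obtain item~\ref{iinter}.

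For item~\ref{isecond} write $f_j=p+cb/2$ and $g_j=p-cb/2$. Then $f_{2j}-g_{2j}=bp+cb'$. Combining the second inequalities~\eqref{eschur} for $f$ and~$g$, we find
\begin{equation}
\label{ediff}
\Bigl|cb'+\frac{1+c^2}\sigma bp\Bigr|\le2\sigma-\frac{|f_j|^2+|g_j|^2}\sigma=2\sigma(\nu_0^2-\nu^2),
\end{equation}
where $\nu=|p|/\sigma$ and $\nu_0=\sqrt{1-s^2/X^2}$. Hence $\nu\le\nu_0$ and
$$
|b'|\le2s\nu\cosh h+X(\nu_0^2-\nu^2).
$$
The maximum of the right-hand side over all real $\nu$ is $X(1+s^2/16)=X\kappa^2$. If $X^2\le2s^2$, then $X\nu_0\le s$, and the right-hand side is strictly increasing on $[0,\nu_0]$. Therefore $|b'|\le2s\nu_0\cosh h$, which is~\eqref{esecond}.

In the case of equality $\nu=\nu_0$. Then~\eqref{ediff} determines~$p$ and gives ${|f_j|=|g_j|=\sigma}$. By~\eqref{emob}, this determines $f$ and~$g$.
\end{proof}

\subsection{Integration over the Fibers}
\label{ssfiber}

Write the variables as $\xi=(\xi_1,\ldots,\xi_{r-1})$ and~$y$. Let $P,Q\in\Z[\xi^{\pm1}][y]$ be not divisible by~$y$, and not necessarily coprime. Write
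$$
P(\xi,0)=AP_0,\qquad Q(\xi,0)=AQ_0,\qquad R=P/Q,\qquad R_0=P_0/Q_0,
$$
where $A,P_0,Q_0\in\Z[\xi^{\pm1}]$ and $P_0,Q_0$ are coprime.

For almost every $\xi$ on the torus, let $G_\xi(y)$ be the outer function with $G_\xi(0)>0$ and $|G_\xi|=\max\{|P|,|Q|\}$ on the circle; see~\cite{Du70} for the basic facts on outer functions. Then $P/G_\xi$ and $Q/G_\xi$ are Schur functions of~$y$. In particular,
$$
h=h(\xi)=\log G_\xi(0)-\log\max\{|AP_0|,|AQ_0|\}
$$
is non-negative. Integrating over~$\xi$, we obtain
\begin{equation}
\label{efiber}
m(P,Q)=m(A)+\hgt(R_0)+\int h.
\end{equation}
If $R_0$ is unimodular, then, multiplying our two Schur functions by constants of modulus~$1$, we can write $R/R_0=f/g$ with $f(0)=g(0)=e^{-h}$. Thus Lemma~\ref{lschur} applies to $R/R_0$ on almost every fiber.

\begin{lemma}
\label{lunimod}
If $R_0$ is unimodular and $R\ne R_0$, then
$$
m(P,Q)\ge\hgt(R_0)+\arsinh\bigl(e^{-2\hgt(R_0)}/4\bigr).
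$$
\end{lemma}

\begin{proof}
Write $R/R_0=1+Sy^j+\cdots$ with $S\ne0$. The lowest coefficient of $PQ_0-QP_0$ is $AP_0Q_0S$. It is an integer Laurent polynomial, so
$$
\int\log|S|\ge-m(A)-2\hgt(R_0).
$$
Lemma~\ref{lschur} gives $h\ge\arsinh(|S|/4)$. The function $z\mapsto\arsinh(e^z/4)$ is convex, with slope between $0$ and~$1$. We conclude by Jensen's inequality and~\eqref{efiber}.
\end{proof}

\begin{corollary}
\label{cgap}
If a non-zero $R\in\Q(x_1,\ldots,x_r)$ is not a signed monomial, then $\hgt(R)\ge\arsinh(1/4)>0.247$.
\end{corollary}

\begin{proof}
For $r=0$ the height is at least $\log2$. For $r\ge1$, multiply $R$ by a power of~$y$ and write it as above, with $P,Q$ coprime. If $R_0$ is a signed monomial, use Lemma~\ref{lunimod}. Otherwise use~\eqref{efiber} and induction.
\end{proof}

\section{A Characterization of Binomials}
\label{sbinom}

In this section $\xi$ is a single variable. We show that item~\ref{ifirst} of Lemma~\ref{lschur} leaves very few possibilities for the first coefficient.

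\begin{proposition}
\label{pbinom}
Let $S=B/A$ with non-zero $A,B\in\Z[\xi^{\pm1}]$. Assume that
$$
m(A)+\int\arsinh(|S|/4)\le\mu.
$$
Then $S$ is a signed monomial, or a signed monomial times $1\pm\xi^k$ with $k\ge1$.
\end{proposition}

\begin{proof}
We may assume that $A,B$ are polynomials with positive constant terms. Let $G$ be the outer function with $G(0)>0$ and $\log|G|=\log|A|+\arsinh(|S|/4)$ on the circle. The functions $q=A/G$ and $p=B/G=Sq$ are bounded in the disc and have real Taylor coefficients. They satisfy
$$
|p|=2(1-|q|^2)\quad\text{on the circle},\qquad c:=q(0)>0.7239\,A(0).
$$
Since $c\le1$, we have $A(0)=1$, and so $S\in\Z[[\xi]]$. Further,
$$
cS(0)\le\int|p|\le2-2c^2,
$$
which forces $S(0)=1$.

We now use the extremal functions of F.~Riesz for the $H^1$-norm (see \cite[Chapter~8]{Du70}) as test functions. Let $\varphi=\sum\varphi_n\xi^n$ be a real polynomial without zeros in the closed disc. Put
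$$
S/\varphi=\sum_{i\ge0}\rho_i\xi^i,\qquad t_n=\sum_{i\ge0}\varphi_{n+i}\rho_i,\qquad\Sigma=\sum_{n\ge1}t_n^2.
$$
These numbers $t_n$ involve only the terms of $S$ of degree at most $\deg\varphi$. We have
$$
\sum_{n\ge0}q_nt_n=\int p\,\bar\varphi/\varphi\le\int|p|=2-2\sum_{n\ge0}q_n^2.
$$
Since $q_nt_n+2q_n^2\ge-t_n^2/8$, it follows that $ct_0+2c^2-\Sigma/8\le2$. Hence
\begin{equation}
\label{etest}
0.7239\,t_0-\Sigma/8<0.952.
\end{equation}

Assume that $S\ne1$, and write $S=1+a\xi^k+\cdots$ with $a\ne0$. If $|a|\ge2$, then $\varphi=1+\frac12\operatorname{sgn}(a)\xi^k$ gives $t_0\ge1.75$ and $\Sigma=0.25$, contradicting~\eqref{etest}. So $\eta=a\xi^k$ is a signed monomial.

Assume that $S\ne1+\eta$, and let the next term have degree~$l$. Write it as $b\zeta$, where $\zeta=\eta^n$ if $l=nk$, and $\zeta=\xi^l$ if $k\nmid l$. Let $\eps$ be the sign of~$b$, and take $\varphi=1+0.4\eta+0.4\eps\zeta$. Up to degree~$l$ we have
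$$
S/\varphi=1+0.6\sum_{i\ge1}(-0.4)^{i-1}\eta^i+(b-0.4\eps)\zeta.
$$
Put $\chi=\eps(-0.4)^{n-2}$ if $l=nk$, and $\chi=0$ if $k\nmid l$. Then
$$
t_0=1.08+0.4|b|-0.096\chi,\qquad\Sigma\le0.39+0.192\chi.
$$
If $\chi\le0.4$, then $t_0\ge1.44$ and $\Sigma\le0.47$. If $\chi=1$ and $b\ge2$, then $t_0\ge1.78$ and $\Sigma\le0.59$. Both contradict~\eqref{etest}.

There remains the case $S=1+\eta+\eta^2+\cdots$. If $S$ has a term of degree strictly between $2k$ and $3k$, let $d\zeta$, with $\zeta$ a power of~$\xi$, be the first one. Otherwise put $\zeta=\eta^3$ and let $d\in\Z$ be the coefficient of~$\zeta$ in~$S$. Take
$$
\varphi=1+0.4\eta+0.3\eta^2+\lambda\zeta,
$$
with $\lambda=0.2$ if $d>0$ and $\lambda=-0.2$ if $d\le0$. Up to the degree of $\zeta$ we have
$$
S/\varphi=1+0.6\eta+0.46\eta^2-0.364\eta^3+(d-\lambda)\zeta.
$$
This gives the following values.
$$
\begin{array}{l|l|l}
\text{case}&t_0\text{ is at least}&\Sigma\\ \hline
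\zeta\ne\eta^3&1.538&0.58^2+0.3^2+0.2^2+0.12^2+0.092^2<0.49\\
\zeta=\eta^3,\ d\le0&1.4108&0.488^2+0.18^2+0.2^2<0.32\\
\zeta=\eta^3,\ d\ge1&1.4652&0.672^2+0.42^2+0.2^2<0.67
\end{array}
$$
In each row the left-hand side of~\eqref{etest} exceeds $0.97$, a contradiction.
\end{proof}

\section{Rational Functions of Several Variables}
\label{sseveral}

The result of this section is more general than Theorem~\ref{tseveral}.

\begin{theorem}
\label{theight}
Let $R\in\Q(x_1,\ldots,x_r)$ be non-zero and non-degenerate, with $\hgt(R)\le\mu$. Then $R$ is a signed monomial times $T(u,v)$, for some independent signed monomials $u,v$. In particular, $\hgt(R)=\mu$.
\end{theorem}

To deduce Theorem~\ref{tseveral}, take $R=F/F(x_1^{-1},\ldots,x_r^{-1})$. This fraction is in lowest terms, is non-degenerate, and has height $m(F)$. If $m(F)\le\mu$, then, comparing numerators, $F$ is a signed monomial times $1+u+uv$. Conversely, every sum of three signed monomials with non-collinear exponents has this shape, and its measure is~$\beta$.

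We derive Theorem~\ref{theight} from two propositions.

\begin{proposition}
\label{ptie}
In the notation of Subsection~\ref{ssfiber}, assume that $R=1+Sy^j+O(y^{j+1})$ with $j\ge1$, where $S\in\Q(\xi)$ is degenerate, but is not a constant multiple of a monomial. If $m(P,Q)\le\mu$, then $R=T(u,v)$ for some independent signed monomials $u,v$.
\end{proposition}

\begin{proposition}
\label{pone}
Let $R\in\Q(y)$ be non-zero and not unimodular, with $\hgt(R)\le\mu$. Then $R$ or $1/R$ is a signed monomial times $1\pm y^k$, with $k\ge1$.
\end{proposition}

\subsection{Proof of Theorem~\ref{theight}}

Here we take the two propositions for granted and argue by induction on~$r$. For $r\le1$ every function is degenerate, so let $r\ge2$. Write $R=P/Q$ in lowest terms.

Assume first that $\ini_\omega R$ is a signed monomial for every $\omega\ne0$. This monomial is locally constant in~$\omega$, hence constant, and we may assume that it is~$1$. Consider the Newton polytope of $Q(P-Q)$. When $\omega$ selects one of its vertices, $\ini_\omega(R-1)$ is a constant times $x^e$, where $e$ depends only on the vertex and $\omega\cdot e>0$. One and the same $e$ cannot serve for both $\omega$ and~$-\omega$. Hence two vertices joined by an edge have different~$e$.

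Let $\omega\ne0$ be a rational vector selecting this edge. Then $\ini_\omega(R-1)$ is not a constant multiple of a monomial. It is degenerate, because $\ini_\omega Q$ and $\ini_\omega(P-Q)$ are supported on lines parallel to the edge. After a change of variables from $\mathrm{GL}_r(\Z)$ we may take $\omega=(0,\ldots,0,1)$, and Proposition~\ref{ptie} gives the result.

Now assume that $\ini_\omega R$ is not a signed monomial for some $\omega\ne0$. We can choose $\omega$ rational. Changing the variables and multiplying $R$ by a power of~$y$, we are in the situation of Subsection~\ref{ssfiber}, with $R_0$ not a signed monomial. If $R=R_0$, we conclude by induction, so let $R\ne R_0$. By Corollary~\ref{cgap} and~\eqref{efiber},
$$
0.247<\hgt(R_0)\le\mu.
$$
If $R_0$ were unimodular, Lemma~\ref{lunimod} would give
$$
\hgt(R)>0.247+\arsinh(0.7239^2/4)>0.37.
$$
So it is not unimodular. By induction it is degenerate, and Proposition~\ref{pone} applies to it. Inverting $R$ and multiplying it by a signed monomial if necessary, we may assume that $P_0=1+u$ and $Q_0=1$, where $u$ is a non-constant signed monomial in~$\xi$.

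Jensen's formula gives $\hgt(1+u)=\mu$. Thus~\eqref{efiber} implies that $m(A)=0$ and $h=0$ almost everywhere. This means that on almost every fiber one of the Schur functions $P/G_\xi$, $Q/G_\xi$ is a constant of modulus~$1$. Therefore $R$ is a Schur function of $y$ when $|1+u|<1$, and $1/R$ is one when $|1+u|>1$. Write $R=1+u+Sy^j+\cdots$ with $S\ne0$. In both cases~\eqref{eschur} gives
$$
|S|\le\bigl|1-|1+u|^2\bigr|=|1+u+u^2|.
$$
Now $AS$, the lowest coefficient of $P-(1+u)Q$, is an integer Laurent polynomial. It follows that $V=S/(1+u+u^2)$ has height at most $m\bigl(A(1+u+u^2)\bigr)=0$. By Corollary~\ref{cgap}, it is a signed monomial. So~\eqref{emob} applies to $R$ on the fibers with $|1+u|<1$, with $\gamma=-uV$. It yields $R=T(u,-Vy^j)$ on these fibers, and hence identically. \qed

\subsection{Proof of Proposition~\ref{ptie}}

We may take $P_0=Q_0=1$. By~\eqref{efiber} and Lemma~\ref{lschur},
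\begin{equation}
\label{ebudget}
m(A)+\int h\le\mu,\qquad h\ge\arsinh(|S|/4).
\end{equation}
The lowest coefficient of $P-Q$ is $AS$, so the reduced denominator of $S$ divides~$A$, and its measure is at most that of~$A$. Proposition~\ref{pbinom} now shows that
$$
Sy^j=(1-\eta)w,
$$
where $\eta$ is a non-constant signed monomial in~$\xi$, and $w$ is $y^j$ times a signed monomial in~$\xi$. Since $\eta$ is uniformly distributed on the circle, we can use~\eqref{enota}--\eqref{eint3}. Put $\Delta=h-h_1\ge0$. Then~\eqref{ebudget} and~\eqref{eint1} give
\begin{equation}
\label{eslack}
m(A)+\int\Delta<0.013.
\end{equation}
Observe that the first non-zero coefficient of $R-1-(1-\eta)w$, multiplied by~$A$, is an integer Laurent polynomial: it is the lowest coefficient of ${P-Q-(1-\eta)wQ}$.

\paragraph{There are no terms between $y^j$ and $y^{2j}$.}
Otherwise let $a(\xi)y^i$ be the first one. Then $\int\log|a|\ge-m(A)$, and
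$$
\int\log\frac{|a|}{4e^{h_1}\kappa}\ge-m(A)-1.754
$$
by~\eqref{eint1} and~\eqref{eint2}. The function $z\mapsto\frac12\log(1+e^{2z})$ is convex, with slope between $0$ and~$1$. Hence item~\ref{iinter} of Lemma~\ref{lschur} implies that
$$
m(A)+\int\Delta\ge\tfrac12\log(1+e^{-3.508})>0.014,
$$
contradicting~\eqref{eslack}.

Thus $R=1+(1-\eta)w+S_2w^2+O(y^{2j+1})$ with $AS_2\in\Z[\xi^{\pm1}]$. Put
$$
U=\frac{2S_2-(1-\eta)^2}{1-\eta^2}.
$$
Item~\ref{isecond} of Lemma~\ref{lschur} applies, with $|b'|=st|U|/2$ and $X=4\sinh h$.

\paragraph{A pointwise inequality.}
We claim that almost everywhere
\begin{equation}
\label{epoint}
\min\{1,10s\}\cdot W(1+|U|^2)\le\tfrac1{40}e^{40(\Delta+W)-1}.
\end{equation}
The right-hand side is at least $\Delta+W$, so~\eqref{epoint} holds whenever $W|U|^2\le\Delta$.

If $X^2\le2s^2$, then~\eqref{esecond} gives
$$
t^2|U|^2\tanh^2h\le16(\sinh^2h-\sinh^2h_1)\le32\Delta\sinh h\cosh h.
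$$
The function $\sinh h/\cosh^3h$ increases as long as $\sinh^2h\le1/2$, which is the case here. It is therefore at least $s/(4\kappa^3)$, and we obtain $W|U|^2\le\Delta$.

Now let $\rho=X/s>\sqrt2$. From $|b'|\le X\kappa^2$, $\kappa\le\sqrt5/2$ and $t\le2$ we get
$$
W|U|^2\le\frac{\kappa X^2}{32s}\le0.035\,\frac{X^2}s,\qquad W\le\frac s{32}=\frac{X^2}{32\rho^2s}.
$$
Note also that $h_1\le\arsinh(1/2)<0.4813$. If $\Delta\ge1/4$, then $X\le2e^h\le3.24e^\Delta$, and the left-hand side of~\eqref{epoint} is at most
$$
0.51X^2\le6e^{2\Delta}\le\tfrac1{40}e^{40\Delta-1}.
$$
If $\Delta<1/4$, then $\cosh h<1.28$, whence $\Delta\ge0.195(X-s)$. For $\sqrt2<\rho\le4$ we have $0.035\rho\le0.195(1-1/\rho)$, as one sees by concavity from the endpoints. So again $W|U|^2\le\Delta$. For $\rho>4$ we have $\Delta\ge0.146X$. The left-hand side of~\eqref{epoint} is then at most $0.37X^2\le18\Delta^2$, while the right-hand side is at least $10e\Delta^2$, because $e^z\ge e^2z^2/4$ for $z\ge0$. This proves~\eqref{epoint}.

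\paragraph{We have $U=\pm1$.}
We use the congruence $U^2\equiv1\bmod4$, in the spirit of~\cite{BDM07}. Explicitly,
$$
U^2-1=\frac{4(S_2-1+\eta)(S_2+\eta-\eta^2)}{(1-\eta^2)^2}.
$$
If this function is not zero, then
$$
\int\log(1+|U|^2)\ge\int\log|U^2-1|\ge\log4-2m(A).
$$
The density of $s$ on $[0,0.1]$ is below $0.32$, so $\int\log\min\{1,10s\}\ge-0.032$. Also $\int\log W\ge-\log128-0.173$ by~\eqref{eint2}. Taking logarithms in~\eqref{epoint} and integrating, we find
$$
40\int(\Delta+W)-1\ge\log\frac{160}{128}-0.205-2m(A)\ge-2m(A).
$$
With~\eqref{eint3} this gives $m(A)+\int\Delta\ge0.025-0.0116>0.013$, contradicting~\eqref{eslack}.

\paragraph{Conclusion.}
Put $R_*=T(w,\eta w)$ if $U=-1$, and $R_*=T(-\eta w,-w)$ if $U=1$. A direct expansion shows that $R=R_*+O(y^{2j+1})$. The function~$h$ attached to $R_*$ in Subsection~\ref{ssfiber} is the logarithmic measure $h_0$ of $1+w+\eta w^2$, viewed as a polynomial in~$w$. Clearly $\int h_0=\mu$.

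Write $\eta=e^{2i\phi}$. After a rotation, the roots of $1+w+\eta w^2$ become the solutions of $z+1/z=-e^{-i\phi}$, and their moduli are $e^{\pm h_0}$. Separating the real and imaginary parts, we obtain
$$
\frac{s^2}{\sinh^2h_0}+\frac{t^2}{\cosh^2h_0}=16.
$$
In particular, $16\sinh^2h_0\le4s^2/3$. Hence $h>h_0$ whenever $X^2>2s^2$. When $X^2\le2s^2$, inequality~\eqref{esecond} reads
$$
\frac{s^2}{\sinh^2h}+\frac{t^2}{\cosh^2h}\le16,
$$
that is, $h\ge h_0$. Now~\eqref{ebudget} forces $h=h_0$ almost everywhere. So equality holds in~\eqref{esecond}, for both $R$ and~$R_*$. By the uniqueness statement of Lemma~\ref{lschur}, we have $R=R_*$. \qed

\subsection{Proof of Proposition~\ref{pone}}

We add a variable without increasing the height. Multiplying $R$ by a signed monomial, we write $R=P/Q$ with coprime $P,Q\in\Z[y]$ having positive constant terms. Since $M(P),M(Q)\le\beta<2$, we have $P(0)=Q(0)=1$, and the leading coefficients are $\pm1$. Inverting $R$ if necessary, we may assume that $n=\deg P\ge\deg Q$. Put $P^*=y^nP(1/y)$ and $Q^*=y^nQ(1/y)$, so that $\eps=P^*(0)=\pm1$. With a new variable~$\xi$, set
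$$
\tilde P=P+\xi Q^*,\qquad\tilde Q=Q+\xi P^*,\qquad\tilde R=\tilde P/\tilde Q.
$$
On the torus $|\tilde P|=|\tilde Q|$. Hence, by Jensen's formula in~$\xi$,
$$
m(\tilde P,\tilde Q)=m(\tilde P)=\hgt(R)\le\mu.
$$
Since $R$ is not unimodular, we can write
$$
R=1+ay^k+\cdots,\qquad QQ^*-PP^*=by^l+\cdots,
$$
with non-zero integers $a,b$, and $k\ge1$, $l\ge0$. We have
\begin{equation}
\label{etilde}
\tilde R=R+\frac{\xi(QQ^*-PP^*)}{Q(Q+\xi P^*)}.
\end{equation}

Suppose first that $l>k$. Apply Subsection~\ref{ssfiber} to $\tilde P,\tilde Q$. On almost every fiber $\tilde R=f/g$ with $f(0)=g(0)=e^{-h}$, and
$$
h\ge h_*:=\arsinh(1/4),\qquad\int h\le\mu.
$$
Write $\eps\xi=e^{i\theta}$ and $\tau=\frac12\tan(\theta/2)$. By~\eqref{etilde}, the coefficients of $\tilde R$ below $y^l$ do not depend on~$\xi$, and the coefficient of $y^l$ is a constant plus $i\eps b\tau$. Fix one fiber with $h\le\mu$, and mark its data by a prime. The function $fg'-f'g$ is bounded by~$2$, and its coefficient at $y^l$ has modulus $e^{-h-h'}|b||\tau-\tau'|$. Hence $e^h\ge|\tau-\tau'|/(2\beta)$. Since $2\beta e^{h_*}<3.6$, we obtain
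$$
h\ge h_*+\log^+(|\tau-\tau'|/3.6).
$$
The density of $\tau$ is even and decreases with $|\tau|$, so the integral of the last term is smallest when $\tau'=0$. Thus
$$
\int h\ge h_*+\frac2\pi\Ti\Bigl(\frac1{7.2}\Bigr)>0.247+0.088>\mu,
$$
a contradiction.

So $l\le k$. Replacing $\xi$ by $\xi y^{k-l}$ in~\eqref{etilde}, we get $\tilde R=1+Sy^k+\cdots$, where $S=a+b\xi$ if $l<k$, and $S=a+b\xi/(1+\eps\xi)$ if $l=k$. Proposition~\ref{ptie} shows that $\tilde R=T(u,v)$. Now $R=\ini_\omega\tilde R$ for some non-zero $\omega\in\R^2$. Up to signed monomial factors, these initial forms of $T(u,v)$ are $1$, $(1+u)^{\pm1}$, $(1+v)^{\pm1}$ and $(1+uv)^{\pm1}$. Since $R$ is not unimodular and depends only on~$y$, the proposition follows. \qed

\section{Short Multiples}
\label{sshort}

The \textsl{length} of a Laurent polynomial is the sum of the absolute values of its coefficients.

\begin{theorem}
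\label{tshort}
For every $C>0$ there exists $B$ such that every non-zero $R\in\Q(z)$ with $\hgt(R)\le C$ is a quotient of two integer Laurent polynomials of length at most~$B$.
\end{theorem}

The proof is a pigeonhole argument of the kind used by Pisot to establish rationality of integer power series. The boxes are counted by means of entropy, as in the partial colouring method of Beck~\cite{Be81} and Spencer~\cite{Sp85}.

\begin{proof}
Write $R=P/Q$ with coprime $P,Q\in\Z[z]$. Let $G$ be the outer function with $|G|=\max\{|P|,|Q|\}$ on the circle and $G(0)=e^{\hgt(R)}$. The Schur functions $f=P/G$ and $g=Q/G$ have real coefficients. Put $\eps=e^{-C}/2$.

If $u,v\in\Z[z^{\pm1}]$ and $uQ\ne vP$, then the lowest coefficient of
$$
ug-vf=(uQ-vP)/G
$$
has modulus at least $2\eps$. So it suffices to find $(u,v)\ne(0,0)$, of bounded length, such that all the coefficients of $ug-vf$ have modulus at most~$\eps$.

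Fix an integer $K$ with $\log(2K+1)>3/\eps$. Let $\eta\in(0,1/4)$ be small in terms of $K$ and~$\eps$.

For every $\delta>0$ there is $L(\delta)$ with the following property: if $0\in\mathcal A\subset\Z$ and $|\mathcal A|\le1+2/\delta$, then some non-empty $I\subset\Z$ satisfies
\begin{equation}
\label{efolner}
|I|\le L(\delta),\qquad|I+\mathcal A|\le(1+\eta)|I|.
\end{equation}
Indeed, the $n$-fold sumset of $\mathcal A$ has at most $(n+1)^{|\mathcal A|}$ elements, so one of these sumsets, with $n$ bounded in terms of $\delta$ and~$\eta$, will do. Define $\delta_1=1$ and $\delta_{k+1}=\min\{\delta_k/2,\eta/L(\delta_k)\}$.

Put $\rho_n=f_n^2+g_n^2$, with $\rho_n=0$ for $n<0$. Since $\sum\rho_n\le2$, there is $k\le1+2/\eta$ such that the terms with $\delta_{k+1}\le\rho_n<\delta_k$ add up to at most~$\eta$. Choose $I$ as in~\eqref{efolner} for $\delta=\delta_k$ and $\mathcal A=\{0\}\cup\{n:\rho_n\ge\delta_k\}$. Then $|I|$ is bounded in terms of~$C$. The numbers $\tau_n=\sum_{i\in I}\rho_{n-i}$ satisfy
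$$
\tau_n\le2,\qquad\sum_n\tau_n\le2|I|,\qquad\tau_n\le\eta+|I|\delta_{k+1}\le2\eta\quad(n\notin I+\mathcal A).
$$

Let $u,v$ be supported on~$I$, with independent coefficients uniformly distributed in $\{-K,\ldots,K\}$. The coefficients $Y_n$ of $ug-vf$ satisfy
$$
\mathbb EY_n^2\le K^2\tau_n,\qquad\mathbb EY_n^4\le3K^4\tau_n^2.
$$
Let $Z_n$ be the integer nearest to $Y_n/\eps$, rounding down in case of a tie. Then $|Z_n|\le2|Y_n|/\eps$ and $|Z_n|\le Z_n^4$, whence
$$
\mathbb E|Z_n|\le\min\{3K/\eps,\ 48(K/\eps)^4\tau_n^2\}.
$$
By Gibbs' inequality, the entropy of $Z_n$ satisfies, for any $\lambda\in(0,1)$,
$$
\mathrm H(Z_n)\le\log\frac{1+\lambda}{1-\lambda}+\mathbb E|Z_n|\log\frac1\lambda.
$$
Taking $\lambda=e^{-1/K}$, we get $\mathrm H(Z_n)\le\log(2K+1)+3/\eps$ for all~$n$. For $n\notin I+\mathcal A$ we take $\lambda=\tau_n^2$ and get $\mathrm H(Z_n)\le C_1\tau_n^{3/2}$, where $C_1$ depends only on $K$ and~$\eps$. (This is trivial when $\tau_n=0$.) So the entropy of the whole sequence $(Z_n)$ is at most
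$$
(1+\eta)|I|\bigl(\log(2K+1)+3/\eps\bigr)+2C_1\sqrt{2\eta}\,|I|.
$$
For small $\eta$ this is less than $2|I|\log(2K+1)$, the entropy of $(u,v)$. Hence two distinct pairs produce the same sequence $(Z_n)$. Their difference has the required properties, with $B=2K|I|$.
\end{proof}

\section{Passing to the Limit}
\label{slimit}

We prove a version of Theorem~\ref{tmain} for arbitrary rational functions.

\begin{theorem}
\label{tratio}
There exist $\delta>0$ and a finite set $\mathcal F\subset\Q(z)$ such that every non-zero $R\in\Q(z)$ with $e^{\hgt(R)}<\beta+\delta$ is a signed monomial times
\begin{itemize}
\item either $R_1(z^d)$, with $R_1\in\mathcal F$ and $d\ge1$,
\item or $T(\pm z^k,\pm z^l)$, with $k,l\in\Z$ and $kl(k+l)\ne0$.
\end{itemize}
\end{theorem}

For $a\in\Z^r$ we write $z^a=(z^{a_1},\ldots,z^{a_r})$. A sequence of vectors $a^{(n)}\in\Z^r$ is called \textsl{generic} if every non-zero $b\in\Z^r$ is orthogonal to only finitely many of its terms. We need two known results.

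\begin{theorem}[Lawton~\cite{La83}]
\label{tlawton}
If $P$ is a non-zero Laurent polynomial and $(a^{(n)})$ is generic, then $m\bigl(P(z^{a^{(n)}})\bigr)\to m(P)$.
\end{theorem}

\begin{theorem}[Bombieri and Zannier; see {\cite[Appendix]{Sc00}} and~\cite{BMZ07}]
\label{tbz}
Let $P,Q\in\Q[x_1,\ldots,x_r]$ be coprime. There is a constant $c(P,Q)$ with the following property. If $a\in\Z^r$ and $\zeta\in\C^\times$ satisfy $P(\zeta^a)=Q(\zeta^a)=0$, then $\zeta$ is a root of unity, or $a$ is orthogonal to a non-zero integer vector of norm at most $c(P,Q)$.
\end{theorem}

\subsection{Proof of Theorem~\ref{tratio}}

Assume the contrary, and enumerate the elements of $\Q(z)$. For every $n$ there is $R^{(n)}$, of height at most $\mu+1/n$, which has neither of the two shapes when $\mathcal F$ consists of the first $n$ elements. By Theorem~\ref{tshort}, after passing to a subsequence we can write
$$
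R^{(n)}=P_n/Q_n,\qquad P_n=P(z^{a^{(n)}})\ne0,\qquad Q_n=Q(z^{a^{(n)}})\ne0,
$$
with fixed integer Laurent polynomials $P,Q$ in $r$ variables. Choose the subsequence and the representation with $r$ minimal. Then $(a^{(n)})$ is generic: if infinitely many terms lay in a sublattice $b^\perp$, we could lower $r$ by using a basis of this sublattice. Cancelling a common factor, we may assume that $P$ and $Q$ are coprime. Put $R=P/Q$.

For large $n$, distinct monomials of $P$, and of $Q$, remain distinct after the substitution. So the greatest common divisor of $P_n$ and $Q_n$ is primitive. By Theorem~\ref{tbz}, its non-zero roots are roots of unity. Its measure is therefore~$1$, and
$$
\hgt(R^{(n)})=m(P_n,Q_n)=m(P_n)+\int\log^+|Q_n/P_n|.
$$
The first term tends to $m(P)$ by Theorem~\ref{tlawton}. By genericity, the images of the Haar measure under $z\mapsto z^{a^{(n)}}$ converge weakly to the Haar measure of the torus. The function $\log^+|Q/P|$, extended by $0$ on the zeros of~$P$, is non-negative and lower semicontinuous. Hence
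$$
\hgt(R)\le\liminf\hgt(R^{(n)})\le\mu.
$$
If $R$ is degenerate, then infinitely many $R^{(n)}$ have the first shape, with one and the same~$R_1$. Otherwise Theorem~\ref{theight} and genericity show that $R^{(n)}$ has the second shape for large~$n$. Both contradict the choice of $R^{(n)}$. \qed

\subsection{Proof of Theorem~\ref{tmain} and Corollary~\ref{cmain}}

Let $F$ be nonreciprocal with $M(F)<\beta+\delta$. The fraction $F(z)/F(1/z)$ is in lowest terms and has height $m(F)$, so Theorem~\ref{tratio} applies to it. In the first case $F=\pm E(z^d)$, where $E$ is the reduced numerator of $R_1$ with the powers of $z$ removed. In the second case put $u=\pm z^k$ and $v=\pm z^l$. Up to a signed monomial, $F$ is the trinomial $1+u+uv$ divided by its greatest common divisor with $1+v+uv$. The roots of this divisor satisfy $1+u+u^2=0$, so they are roots of unity. This proves Theorem~\ref{tmain}.

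The polynomials $E(z^d)$ have only finitely many different measures. When computing $M(z^n\pm z^k\pm1)$ we may assume that $n$ and $k$ are coprime, and a sequence of distinct coprime pairs is generic. By Theorem~\ref{tlawton}, the set $\mathcal L$ has no limit point below $\beta+\delta$ other than possibly~$\beta$.

Finally, let $n\equiv2\bmod3$. Selmer~\cite{Se56} proved that $(z^n+z+1)/(z^2+z+1)$ is irreducible for $n\ge5$, and it is clearly nonreciprocal. Boyd~\cite{Bo81} proved that its logarithmic measure is
$$
\mu-\frac{\sqrt3\,\pi}{6n^2}+O(n^{-3}).
$$
So $\mathcal L$ has infinitely many elements below $\beta$, and they accumulate at $\beta$ and nowhere else. This proves Corollary~\ref{cmain}. \qed

{\footnotesize
\begin{thebibliography}{99}

\bibitem{Be81}
J.~Beck, Roth's estimate of the discrepancy of integer sequences is nearly sharp, \textit{Combinatorica} \textbf{1} (1981), 319--325.

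\bibitem{BMZ07}
E.~Bombieri, D.~Masser, U.~Zannier, Anomalous subvarieties---structure theorems and applications, \textit{Int. Math. Res. Not.} (2007), Art.~ID rnm057.

\bibitem{BDM07}
P.~Borwein, E.~Dobrowolski, M.~J.~Mossinghoff, Lehmer's problem for polynomials with odd coefficients, \textit{Ann. of Math.} \textbf{166} (2007), 347--366.

\bibitem{BHM04}
P.~Borwein, K.~G.~Hare, M.~J.~Mossinghoff, The Mahler measure of polynomials with odd coefficients, \textit{Bull. London Math. Soc.} \textbf{36} (2004), 332--338.

\bibitem{Bo81}
D.~W.~Boyd, Speculations concerning the range of Mahler's measure, \textit{Canad. Math. Bull.} \textbf{24} (1981), 453--469.

\bibitem{DD04}
J.~D.~Dixon, A.~Dubickas, The values of Mahler measures, \textit{Mathematika} \textbf{51} (2004), 131--148.

\bibitem{DS17}
E.~Dobrowolski, C.~Smyth, Mahler measures of polynomials that are sums of a bounded number of monomials, \textit{Int. J. Number Theory} \textbf{13} (2017), 1603--1610.

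\bibitem{Du70}
P.~L.~Duren, \textit{Theory of $H^p$ Spaces}, Academic Press, 1970.

\bibitem{La83}
W.~M.~Lawton, A problem of Boyd concerning geometric means of polynomials, \textit{J. Number Theory} \textbf{16} (1983), 356--362.

\bibitem{Mo00}
A.~Moriwaki, Arithmetic height functions over finitely generated fields, \textit{Invent. Math.} \textbf{140} (2000), 101--142.

\bibitem{Sa44}
R.~Salem, A remarkable class of algebraic integers. Proof of a conjecture of Vijayaraghavan, \textit{Duke Math. J.} \textbf{11} (1944), 103--108.

\bibitem{Sc00}
A.~Schinzel, \textit{Polynomials with Special Regard to Reducibility}, with an appendix by U.~Zannier, Cambridge University Press, 2000.

\bibitem{Se56}
E.~S.~Selmer, On the irreducibility of certain trinomials, \textit{Math. Scand.} \textbf{4} (1956), 287--302.

\bibitem{Sm71}
C.~J.~Smyth, On the product of the conjugates outside the unit circle of an algebraic integer, \textit{Bull. London Math. Soc.} \textbf{3} (1971), 169--175.

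\bibitem{Sm81}
C.~J.~Smyth, On measures of polynomials in several variables, \textit{Bull. Austral. Math. Soc.} \textbf{23} (1981), 49--63.

\bibitem{Sm08}
C.~J.~Smyth, The Mahler measure of algebraic numbers: a survey, in \textit{Number Theory and Polynomials}, London Math. Soc. Lecture Note Ser. \textbf{352}, Cambridge University Press, 2008, 322--349.

\bibitem{Sm18}
C.~J.~Smyth, Closed sets of Mahler measures, \textit{Proc. Amer. Math. Soc.} \textbf{146} (2018), 2359--2372.

\bibitem{Sp85}
J.~Spencer, Six standard deviations suffice, \textit{Trans. Amer. Math. Soc.} \textbf{289} (1985), 679--706.

\end{thebibliography}
}

\end{document}
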